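\documentclass[12pt]{amsart}
\usepackage{palatino}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\def\cH{\mathcal{H}}
\def\cE{\mathcal{E}}
\def\cX{\mathcal{X}}
\def\cG{\mathcal{G}}
\def\cM{\mathcal{M}}
\def\mm{\overline{\mathcal{M}}}
\def\MM{\overline{M}}
\def\EE{\mathbb{E}}
\def\VV{\mathbb{V}}
\def\CC{\mathbb{C}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}
\title{Hyperbolicity of the moduli spaces of canonical divisors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\pagestyle{plain}

\begin{abstract}
Let $g$ be sufficiently large, and let $\mu$ be any partition of $2g-2$. We prove that every nonhyperelliptic component of the compactified coarse moduli space of canonical divisors of type $\mu$ is of general type and satisfies the conjectures of Green--Griffiths and Lang: a proper closed subset contains all entire curves and all subvarieties which are not of general type. The same holds for meromorphic differentials with at least three zeros and poles.

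The proof constructs modular forms with high vanishing at nodal curves and at curves with automorphisms. These are carried over to the strata by differentiation. The number of derivatives required is bounded by counting covers of an elliptic curve.
\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\setcounter{section}{-1}
\section{Introduction}

\subsection{Canonical divisors}
Let $\mu=(m_1,\ldots,m_n)$ be a vector of integers with sum $2g-2$. The moduli space of canonical divisors of type $\mu$ is
$$\cH_g(\mu)=\Big\{[C,p_1,\ldots,p_n]\in\cM_{g,n}\ \Big|\ \mathcal O_C\Big(\sum_{i=1}^n m_ip_i\Big)\cong\omega_C\Big\}\,.$$
The points are labelled, as in \cite{FP}. The connected components were classified by Kontsevich and Zorich \cite{KZ} in the holomorphic case, where all $m_i\geq0$, and by Boissy \cite{Boi} in the meromorphic case. For $g\geq4$, besides hyperelliptic components, there is either one component or there are two, distinguished by the parity of a spin structure.

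Farkas and Pandharipande \cite{FP} point to two basic problems about these spaces: to find their cycle classes and to understand their birational geometry. The first was solved in \cite{BHPSS,HS}. We address the second, in large genus and uniformly in $\mu$.

\subsection{Hyperbolicity}
We work over $\CC$. Moduli stacks are denoted by $\mm_{g,n}$ and their coarse spaces by $\MM_{g,n}$.

\begin{definition}\label{def}
An irreducible projective variety $Y$ is {\em pseudo-hyperbolic} if there is a Zariski closed subset $Z\subsetneq Y$ such that
\begin{enumerate}
\item[(i)] every irreducible subvariety of $Y$ not contained in $Z$ is of general type,
\item[(ii)] every nonconstant holomorphic map $\CC\to Y$ has image in $Z$.
\end{enumerate}
\end{definition}

In particular, $Y$ is of general type, and $Z$ contains all rational and elliptic curves on $Y$. The conjectures of Green--Griffiths and Lang \cite{La} predict that every variety of general type is pseudo-hyperbolic.

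\begin{theorem}\label{main1}
There is an integer $g_0$ with the following property. If $g\geq g_0$ and all parts of $\mu$ are non-negative, then the closure in $\MM_{g,n}$ of every nonhyperelliptic component of $\cH_g(\mu)$ is pseudo-hyperbolic.
\end{theorem}

\begin{theorem}\label{main2}
The same holds, with the same $g_0$, if $\mu$ has a negative part and at least three nonzero parts.
\end{theorem}

The hyperelliptic components of $\cH_g(2g-2)$ and $\cH_g(g-1,g-1)$ are unirational, so they must be excluded.

Both results follow from a statement about $\MM_g$. Let
$$X^+,\,X^-\subset\MM_g$$
be the closures of the images of the even and odd nonhyperelliptic components of $\cH_g(2g-2)$. These {\em subcanonical loci} have codimension $g-2$.

\begin{theorem}\label{main3}
For $g\geq g_0$, every irreducible subvariety $Y\subset\MM_g$ which contains $X^+$ or $X^-$ is pseudo-hyperbolic. The subset $Z$ may be chosen so that
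$$\deg_B\lambda\ \leq\ 2g\,\big(2g(B)-2\big)$$
for every nonconstant map $B\to Y$ from a nonsingular projective curve with image not contained in $Z$.
\end{theorem}

We do not make $g_0$ or $Z$ explicit. Meromorphic vectors with exactly two nonzero parts are not covered.

\subsection{The method}
A curve $B\to\MM_g$ satisfies an Arakelov inequality which bounds $\deg_B\lambda$ by a multiple of $2g(B)-2$ plus local terms. The local terms come from the boundary and from curves with automorphisms. They can be absorbed if $B$ is not contained in the zero locus of a modular form which vanishes strongly enough at all such points.

At the boundary, such forms are provided by a recent theorem of Bakker and Grushevsky \cite{BG}. At curves with automorphisms, we construct them in Section \ref{aut} by a dimension count. The forms may well vanish on the subcanonical loci, so we must differentiate. Two estimates match here:
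\begin{enumerate}
\item[$\bullet$] a form of weight $k$ has multiplicity at most $9gk$ along $X^\pm$ (Section \ref{multi}),
\item[$\bullet$] each derivative increases the weight by only $O(1/g)$ (Sections \ref{arcs} and \ref{restr}).
\end{enumerate}
The weight therefore grows by a bounded factor. Hyperbolicity is deduced in Section \ref{curv}.

\subsection{Related work}
The Kodaira dimension has been studied in many cases.
\begin{enumerate}
\item[$\bullet$] Harris and Mumford \cite{HM} initiated the proof that $\MM_g$ is of general type in large genus. Farkas and Verra \cite{FV} treated odd spin curves, which correspond to $\mu=(2,\ldots,2)$. Gendron \cite{Ge} considered strata with many zeros, and Barros \cite{Ba} proved uniruledness results in small genus.

\item[$\bullet$] Chen, Costantini, and M\"oller \cite{CCM} proved general type for several infinite families of strata, among them the odd component of $\cH_g(2g-2)$ for $g\geq13$.

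\item[$\bullet$] A linear lower bound for the genus of a curve through a general point of $\MM_g$, and its relation to the slope, are given in \cite{Cov}.
\end{enumerate}
These results concern subvarieties through a very general point. Definition \ref{def} requires a single closed subset to contain all the exceptions.

Cusp forms were used to prove hyperbolicity at high level by Nadel \cite{Na} and Brunebarbe \cite{Br}. Section \ref{curv} combines their idea with the use of Higgs fields by Viehweg and Zuo \cite{VZ}. The count of Section \ref{aut} is in the spirit of Tai \cite{Ta}, and differentiation of sections is a technique of \cite{EKL}. The resultants of Section \ref{res} give an effective form of a bound on slopes of direct images which goes back to Xiao \cite{Xi}. Curves of covers of an elliptic curve were used as test curves by Chen \cite{Ch}.

\subsection{Conventions}\label{conv}
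Let $M_g^\circ\subset\MM_g$ be the locus of nonsingular curves with trivial automorphism group. Let $\EE$ be the Hodge bundle, $\lambda=\det\EE$, and $\delta\subset\mm_g$ the total boundary. In local frames on $\mm_g$, the Hodge metric and its dual grow at most logarithmically along $\delta$. Hence sections of $\lambda^k(-\delta)$ have bounded Hodge norm.

On $\mm_{h,n}$, let $\kappa=\langle\omega_{\log},\omega_{\log}\rangle$ be the Deligne pairing. We use the following standard facts \cite{ACG,CH}. The bundle $\kappa$ is ample and is additive on boundary strata. The cotangent lines $\psi_i$ are nef, and $\omega_{\log}$ is nef on the universal curve. On $\mm_g$, we have $\kappa\cong\lambda^{12}(-\delta)$, and $\kappa-\lambda$ is nef.

\section{Arcs and resultants}\label{arcs}

\subsection{Arcs}
Let $C$ be a stable curve of genus $g\geq4$, and let $\gamma\in\Aut(C)$. Choose coordinates $x_1,\ldots,x_N$ on the deformation space $\Def(C)$, where $N=3g-3$, such that
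$$x_j\circ\gamma=\exp(2\pi i\alpha_j)\,x_j\,,\qquad 0\leq\alpha_j<1\,.$$
We call $\alpha_j$ the {\em exponent} of $x_j$ and define a valuation by
$$v_\gamma\Big(\sum_I c_Ix^I\Big)=\min\{\alpha\cdot I\mid c_I\neq0\}\,.$$
Every eigenfunction of exponent $a$ has valuation at least $a$, so $v_\gamma$ does not depend on the coordinates. It is defined on sections of line bundles through local trivializations.

Let $W\subset C$ be the union of the components on which $\gamma$ is not the identity. The {\em size} of $\gamma$ is
$$w(\gamma)=\deg(\omega_C|_W)\,.$$

An {\em arc} is a holomorphic germ $f:\Delta\to\MM_g$ with $f(\Delta\setminus0)\subset M_g^\circ$. Let $t$ be the coordinate on $\Delta$, and let $[C]=f(0)$. After a base change $t=\tau^e$, the arc lifts to $\Def(C)$. The lift intertwines $\tau\mapsto\exp(2\pi i/e)\tau$ with an automorphism $\gamma$ of $C$. We set $w(f)=w(\gamma)$.

Orders of vanishing along the lift are denoted by $\ord_f$ and normalized by $\ord_f(t)=1$. Let $\delta(f)$ be the order of a local equation of $\delta$. Since $\ord_f(x_j)\equiv\alpha_j$ modulo $1$, we have
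\begin{equation}\label{ordv}
\ord_f\ \geq\ v_\gamma\,.
\end{equation}

\subsection{Resultants}\label{res}
Let $\pi:\mathcal C\to\mm_{h,n}$ be the universal curve, and let
$$\chi=2h-2+n\,,\qquad\VV=\pi_*\omega_{\log}^2\,.$$
Since $\omega_{\log}$ is nef and $\pi$-ample, the class $\omega_{\log}+\frac1\chi\pi^*\kappa$ is ample. Fix a large and divisible $r$ for which $\omega_{\log}^r\otimes\pi^*\kappa^{r/\chi}$ is globally generated.

Let $q$ and $\sigma$ be sections of $\omega_{\log}^2$ and $\omega_{\log}^r$ on a fiber of $\pi$. If $\sigma$ vanishes on no component, the norm of $q$ along $\mathrm{div}(\sigma)$ is an element of
$$\langle\omega_{\log}^2,\omega_{\log}^r\rangle=\kappa^{2r}\,.$$
The excluded $\sigma$ have codimension at least $2$ in the total space of $\pi_*\omega_{\log}^r$. The norm therefore extends to a polynomial of degree $r\chi$ in $q$ and degree $2\chi$ in $\sigma$. Every global section $\sigma$ of $\omega_{\log}^r\otimes\pi^*\kappa^{r/\chi}$ thus defines a {\em resultant}
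$$R_\sigma\in H^0\big(\mm_{h,n},\,\Sym^{r\chi}\VV^\vee\otimes\kappa^{4r}\big)\,.$$

\begin{lemma}\label{span}
Let $y\in\cM_{h,n}$. There is an integer $d_0$ such that, for every $M$, the space $\Sym^M\VV_y^\vee$ is spanned by products
$$R_{\sigma_1}\cdots R_{\sigma_l}\cdot P\,,\qquad\deg P\leq d_0\,.$$
\end{lemma}

\begin{proof}
For $0\neq q\in\VV_y$, some $\sigma$ vanishes at no zero of $q$. Hence the only common zero of the $R_\sigma$ in $\VV_y$ is the origin, and $\Sym\VV_y^\vee$ is a finite module over the subalgebra which they generate.
\end{proof}

Let $S\to\mm_{h,n}$ be a map from an irreducible projective variety whose image meets $\cM_{h,n}$. By Lemma \ref{span}, there is a line bundle $H$ on $S$ such that $\Sym^M\VV^\vee\otimes\kappa^{\lfloor4M/\chi\rfloor}\otimes H$ is generically generated by global sections for all $M$. Every subsheaf $\mathcal U\subset\Sym^M\VV$ on $S$ then admits an injection
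\begin{equation}\label{dom}
\mathcal U\ \hookrightarrow\ \big(\kappa^{\lfloor4M/\chi\rfloor}\otimes H\big)^{\oplus\,\mathrm{rk}\,\mathcal U}\,.
\end{equation}

\subsection{Resultants along arcs}
On $\mm_g$, the natural map $\Omega_{\mm_g}\to\VV$ is an isomorphism over $\cM_g$. Through it, we view $R_\sigma$ as a polynomial on the cotangent bundle.

\begin{lemma}\label{ordres}
Let $f$ be an arc, and let $x_j$ be coordinates as above for its automorphism $\gamma$. Write $R_\sigma(\sum y_jdx_j)=\sum_IR_Iy^I$. Then
$$\ord_f(R_I)\ \geq\ \alpha\cdot I-r\,w(f)\,.$$
\end{lemma}

\begin{proof}
For constants $y_j$, consider
$$q=\sum_jy_j\,t^{-\alpha_j}dx_j\,,$$
a meromorphic section of $\omega^2$ on the family of curves over the $\tau$-disk. It is invariant under $\gamma$, and its order in $t$ is greater than $-1$ along every component of $C$. Along a component outside $W$, invariance forces the order to be an integer. So $q$ is regular there.

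Suppose the zeros of $\sigma$ on $C$ are distinct nonsingular points. Up to a unit, $R_\sigma(q)$ is the product of the values of $q$ at the zeros of $\sigma$. Exactly $rw(f)$ of these specialize to $W$, so $\ord_fR_\sigma(q)\geq-rw(f)$. As the $y_j$ are arbitrary, the claim follows.

In general, choose a local section $\sigma_0$ with distinct nonsingular zeros on $C$. The claim holds for $\sigma+c\sigma_0$ with $c\in\CC$ general. The resultant is polynomial in $c$, so the claim holds for $c=0$.
\end{proof}

\section{Curves with automorphisms}\label{aut}

\subsection{Volumes}
The goal of this section is the following result.

\begin{proposition}\label{vanish}
Let $A>0$. For all sufficiently large $g$, there are $k>0$ and a nonzero $s\in H^0(\mm_g,\kappa^k)$ such that
$$v_\gamma(s)\ \geq\ A\,k\,w(\gamma)$$
for every automorphism $\gamma$ of every stable curve of genus $g$.
\end{proposition}

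Throughout the section, $K$ denotes a constant which depends only on $A$ and may change from line to line. Let $\mathsf v_{h,n}=\int_{\mm_{h,n}}\exp(\kappa)$. Up to a power of $2\pi^2$, this is the Weil--Petersson volume $V_{h,n}$. Mirzakhani \cite[Section 3]{Mi} proves
\begin{equation}\label{V1}
\int_{\mm_{h,n}}\exp\Big(\kappa+\sum y_i\psi_i\Big)\ \leq\ \mathsf v_{h,n}\exp\Big(\pi\sum\sqrt{y_i}\Big)\,,\qquad y_i\geq0\,,
\end{equation}
and $V_{h-1,n+4}\leq V_{h,n+2}$. For fixed $n$, Mirzakhani and Zograf \cite{MZ} show that $V_{h,n}$ is asymptotic to a constant times $(4\pi^2)^{\chi}(\chi-1)!/\sqrt h$, where $\chi=2h-2+n$. With $\beta=4\pi^2/(2\pi^2)^{3/2}$, we conclude for all $h$ and $n$ that
\begin{equation}\label{V2}
\mathsf v_{h,n}\leq K^{n+1}\beta^\chi(\chi-1)!\,,\qquad
\mathsf v_{g,0}\geq\frac{\beta^{2g-2}(2g-3)!}{K\sqrt g}\,.
\end{equation}

\subsection{Components of the inertia stack}\label{inertia}
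Let $F$ be a connected component of the stack of pairs $(C,\gamma)$ with $\gamma\neq1$. It is nonsingular and proper, and $F\to\mm_g$ is unramified. Let $(C,\gamma)$ be a general point of $F$, and let $w=w(\gamma)$. The size is constant on $F$: the components fixed pointwise by $\gamma$ form a flat family, since a node joining such a component to $W$ cannot be smoothed equivariantly.

Index the $\gamma$-orbits of components of $C$ by $i=1,\ldots,V$. Let $C_i$ be the normalization of the $i^{th}$ orbit, $e_i$ the order of $\gamma$ on $C_i$, and $w_i$ the degree of $\omega_C$ on $C_i$. The quotient $D_i=C_i/\gamma$ has genus $h_i$. It carries $n_i$ points below the branches of the nodes, and $b_i$ further branch points, of orders $m$. By Riemann--Hurwitz,
$$\chi_i\ =\ \frac{w_i}{e_i}\ =\ 2h_i-2+n_i+\sum\Big(1-\frac1m\Big)\ \geq\ \frac1{42}\,.$$
Therefore
\begin{equation}\label{size}
e_i\,(h_i+n_i+b_i+1)\ \leq\ Kw_i\,.
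\end{equation}

Call $i$ {\em moving} if $e_i\geq2$ and {\em fixed} otherwise. Then $w$ is the sum of the $w_i$ over the moving orbits. Since $(C,\gamma)$ is general, no orbit of nodes can be smoothed equivariantly. In particular, every node lies on $W$. Writing $n=\sum n_i$, we find
\begin{equation}\label{half}
n\ \leq\ 2\sum_{i\text{ moving}}n_i\ \leq\ Kw\,,\qquad V\leq Kw\,.
\end{equation}

A finite \'etale cover of $F$ maps to the product of the moduli spaces of the components of $C$. There, $\kappa=\sum\kappa^{(i)}$, where $\kappa^{(i)}$ is the contribution of $C_i$. The conormal bundle of $F$ has a filtration whose graded pieces are eigenbundles of two kinds. We attach a nef class $u$ to each.
\begin{enumerate}
\item[(a)] A moving orbit $i$ contributes, for every exponent $a/e_i$ with $0<a<e_i$, a bundle of quadratic differentials on $C_i$. These are sections of a line bundle of degree at most $2\chi_i$ on $D_i$, so the rank is at most $2\chi_i+1$. The bundle embeds in $\VV$ for a single component of $C_i$. In accordance with \eqref{dom}, we set $u=4\kappa^{(i)}/w_i$.

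\item[(b)] An orbit of $o$ nodes joining the orbits $i$ and $i'$ contributes $o$ line bundles of class $u=\psi+\psi'$, the sum of the cotangent lines of the two branches. Here $o\leq e_i$. The exponents are nonzero multiples of $1/(e_ie_{i'})$ and are spaced by $1/o$.
\end{enumerate}
Let $(\alpha_j,u_j)$, for $1\leq j\leq c=\mathrm{codim}\,F$, be the list of exponents and classes, repeated according to rank. We define
$$J(F)=\int_{\{x\in\mathbb R_{\geq0}^c\,\mid\,\alpha\cdot x\leq Aw\}}\ \int_F\exp\Big(\kappa+\sum_jx_ju_j\Big)\,dx\,.$$
The inner integral is computed on a finite cover and divided by the degree.

\begin{lemma}\label{count}
The conclusion of Proposition \ref{vanish} holds if $\sum_FJ(F)<\mathsf v_{g,0}$.
\end{lemma}

\begin{proof}
Choose a finite flat cover $M'\to\mm_g$, of degree $D$, by a nonsingular projective variety. Following \cite{KV}, we take $M'$ to be a general complete intersection in a projective bundle whose stacky locus has large codimension. By Bertini, we may assume that each $F'=F\times_{\mm_g}M'$ is nonsingular and that the cover is \'etale over a chosen point of each $F$. We have
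$$h^0(M',\kappa^k)=D\,\mathsf v_{g,0}\,k^N+o(k^N)\,.$$

The valuation $v_\gamma$ filters the structure sheaf of the formal neighborhood of $F'$. The associated graded algebra is the symmetric algebra of the conormal bundle, graded by exponents. The number of conditions imposed by $v_\gamma\geq Akw$ is at most the sum of the $h^0$ of the graded pieces of degree less than $Akw$, twisted by $\kappa^k$.

We may compute the sum on a finite \'etale cover of $F'$ and divide by its degree $d$. Indeed, the direct image of the structure sheaf contains $\mathcal O^{\oplus d}$ after a fixed twist. By \eqref{dom}, the sum is then bounded by
$$\sum_{I\in\mathbb N^c,\ \alpha\cdot I<Akw}h^0\Big(k\kappa+\sum_jI_ju_j+H\Big)\,,$$
with coefficients rounded down and $H$ a fixed ample class. The classes $\kappa$ and $u_j$ are nef. By Fujita vanishing and Riemann--Roch, the number of conditions is at most $D\,J(F)\,k^N+o(k^N)$.

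For large $k$, a nonzero section on $M'$ thus satisfies all the conditions. Its norm $s\in H^0(\mm_g,\kappa^{Dk})$ satisfies $v_\gamma(s)\geq ADkw$ near the chosen point of each $F$. The first nonzero graded piece of $s$ is a section of a vector bundle on $F$, so the inequality holds at all points of $F$.
\end{proof}

\subsection{Estimates for fixed size}

\begin{lemma}\label{fixedw}
For $1\leq w\leq2g-2$, we have
$$\sum_{F\text{ of size }w}J(F)\ \leq\ K^w\sum\ \frac{\sqrt{n!}}{V!}\ \prod_{i=1}^V\frac{\mathsf v_{h_i,n_i+b_i}}{n_i!\,b_i!}\,,$$
where the sum on the right is over the ordered lists $(e_i,h_i,n_i,b_i)_{i=1}^V$ which occur in size $w$.
\end{lemma}

\begin{proof}
Label a pair $(C,\gamma)$ by ordering the orbits and the two kinds of special points of each $D_i$. There are $V!\prod n_i!\,b_i!$ labellings. A labelled pair is recovered from the pointed curves $D_i$ by three choices:
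\begin{enumerate}
\item[$\bullet$] the cyclic covers $C_i\to D_i$, in at most $\prod e_i^{2h_i+n_i+b_i}$ ways,
\item[$\bullet$] an involution of the $n$ points below the nodes, in at most $2^n\sqrt{n!}$ ways,
\item[$\bullet$] equivariant identifications of the fibers over them, in at most $\prod e_i^{n_i}$ ways.
\end{enumerate}
By \eqref{size} and \eqref{half}, the labelled pairs with a given list have degree at most $K^w\sqrt{n!}$ over $\prod\cM_{h_i,n_i+b_i}$.

We compactify by admissible covers. In terms of the classes of $D_i$,
$$\kappa^{(i)}=e_i\Big(\kappa-\sum\frac{\psi}{m^2}\Big)\,,$$
with the sum over the $b_i$ branch points. The cotangent line at a branch of a node is that of its image divided by the ramification order. The inner integral of $J(F)$ can therefore only increase if we replace $\kappa^{(i)}$ by $e_i\kappa$ and the cotangent lines by those of the $D_i$.

Let $X_i$ be the sum of the variables $x_j$ of kind (a) for the orbit $i$. Let $X_O$ be the sum of the variables of kind (b) for an orbit $O$ of nodes. The coefficient of $\kappa$ on $\mm_{h_i,n_i+b_i}$ is
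$$a_i=e_i\,(1+4X_i/w_i)\ \geq\ e_i\,.$$
Let $d_i=3h_i-3+n_i+b_i$. By \eqref{V1}, the integral over $\prod\mm_{h_i,n_i+b_i}$ is at most
$$\prod_i\mathsf v_{h_i,n_i+b_i}\cdot\prod_{i\text{ moving}}a_i^{d_i}\cdot\prod_O\exp\Big(\pi\sqrt{X_O/e_i}+\pi\sqrt{X_O/e_{i'}}\Big)\,.$$

We bound the characteristic function of $\{\alpha\cdot x\leq Aw\}$ by $\exp(Aw-\alpha\cdot x)$. The integral over $x$ then factors over the orbits. In each factor, half of the exponential controls the growth and the other half is integrated.

For a moving orbit $i$, we have $\alpha_j\geq1/e_i$ and $d_i\leq K\chi_i$. Hence
$$a_i^{d_i}\exp\Big(-\frac{X_i}{2e_i}\Big)\leq K^{w_i}\,,\qquad
\prod_j\frac2{\alpha_j}\leq\Big(\prod_{a=1}^{e_i-1}\frac{2e_i}a\Big)^{2\chi_i+1}\leq K^{w_i}\,.$$
For an orbit $O$ of nodes, both
$$\exp\Big(\pi\sqrt{\frac{X_O}{e_i}}+\pi\sqrt{\frac{X_O}{e_{i'}}}-\frac{X_O}{2e_ie_{i'}}\Big)\qquad\text{and}\qquad
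\prod_j\frac2{\alpha_j}\leq\frac{2^o\,e_ie_{i'}\,o^{o-1}}{(o-1)!}$$
are at most $K^{e_i+e_{i'}}$. By \eqref{size} and \eqref{half}, the product of all the factors is at most $K^w$.
\end{proof}

\subsection{Proof of Proposition \ref{vanish}}
We will show that $\sum_FJ(F)/\mathsf v_{g,0}$ tends to $0$. Let $\rho_i=\max(2h_i-2,0)$. Suppose $z\geq1$ is a number with $n\leq Kz$ and $h_i\leq Kz$. By \eqref{V2},
\begin{equation}\label{elem}
\sqrt{n!}\leq(Kz)^{n/2}\,,\qquad\frac1{V!}\leq\frac{\exp(z)}{z^V}\,,\qquad
\frac{\mathsf v_{h_i,n_i+b_i}}{n_i!\,b_i!}\leq K^{h_i+n_i+b_i+1}z^{\rho_i}\,.
\end{equation}

\vspace{5pt}
\noindent{\bf Case 1}: $w\geq g/\sqrt{\log g}$.
\vspace{5pt}

There are at most $K^g$ lists. Apply \eqref{elem} to all orbits with $z=g$. Since $n_i/2-1+\rho_i\leq\chi_i$ and $\sum\chi_i\leq2g-2-w/2$, the bound of Lemma \ref{fixedw} is at most $K^gg^{2g-w/2}$. On the other hand, $\mathsf v_{g,0}\geq K^{-g}g^{2g}$. These sizes contribute at most $K^g\exp(-\frac12g\sqrt{\log g})$ to the ratio.

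\vspace{5pt}
\noindent{\bf Case 2}: $w<g/\sqrt{\log g}$.
\vspace{5pt}

Apart from the genera of the fixed components, there are at most $K^w$ lists. Apply \eqref{elem} to the moving orbits with $z=w$. For a moving orbit,
$$n_i-1+\rho_i\ \leq\ w_i\,.$$
This is clear if $h_i\geq1$. If $h_i=0$, it follows from $w_i\geq1$ for $n_i\leq2$, and from $w_i\geq2(n_i-2)$ for $n_i\geq3$. By \eqref{half}, the factor $\sqrt{n!}/V!$ and the moving orbits together contribute at most $K^ww^w$.

The $\chi_i$ of the $q$ fixed components are positive integers with sum $M=2g-2-w$. By induction on $q$,
$$\sum_{\chi_1+\cdots+\chi_q=M}\ \prod(\chi_i-1)!\ \leq\ K^q(M-1)!\,.$$
By \eqref{V2}, the fixed components, summed over their genera, contribute at most $K^w\beta^{2g-2}(2g-3)!\,g^{-w}$. Size $w$ thus contributes at most $\sqrt g\,(Kw/g)^w$ to the ratio. The sum over $1\leq w<g/\sqrt{\log g}$ tends to $0$.

Lemma \ref{count} completes the proof. \qed

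\section{Multiplicities along the subcanonical loci}\label{multi}

\subsection{A flag of strata}\label{flag}
Let $X$ be either $X^+$ or $X^-$.

\begin{proposition}\label{mult}
For all sufficiently large $g$, every nonzero $s\in H^0(\mm_g,\lambda^k)$ which vanishes on $\delta$ satisfies
$$\mult_X(s)\ \leq\ 9gk\,.$$
\end{proposition}

Let $\cE_m$ be the space of triples $(C,p,\xi)$, where $[C,p]\in\cM_{g,1}$ and $\xi$ is a nonzero holomorphic differential with $\ord_p\xi\geq m$.

We recall how a zero is broken up \cite{KZ}. Suppose $\xi=d(z^{m+1})$ on an embedded disk $|z|<R$ centered at $p$. There is an $\epsilon>0$, depending only on $m$, such that for $|a_j|<\epsilon R^{m-j}$ the polynomial
$$P(z)=z^{m+1}+\sum_{j<m}\frac{a_j}{j+1}\,z^{j+1}$$
has an $(m+1)^{st}$ root close to $z$ on the annulus $R/4<|z|<R/2$. Use this root to glue the disk $|z|<R/2$, with the differential $dP$, to the rest of $(C,\xi)$. The result is a holomorphic family of triples in which the $a_j$ are the Taylor coefficients at $p$.

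Hence $\cE_m$ is nonsingular of codimension $m$ in $\cE_0$, and $\cE_{m+1}\subset\cE_m$ is the reduced divisor of the coefficient $a_m\in H^0(\cE_m,\psi^{m+1})$. For $g-1\leq m\leq2g-3$, the stratum of type $(m,1,\ldots,1)$ is connected \cite{KZ}, so $\cE_m$ is irreducible. Let $\cX\subset\cE_{2g-2}$ be the component corresponding to $X$.

The space $\cE_{g-1}$ surjects onto $\cM_g$, so the pull-back $s_{g-1}$ of $s$ is not zero. For $g-1\leq m\leq2g-4$, let $\nu_m$ be the order of $s_m$ along $\cE_{m+1}$, and let
$$s_{m+1}=\big(s_m/a_m^{\nu_m}\big)\big|_{\cE_{m+1}}\,.$$
Finally, let $\nu_{2g-3}$ be the order of $s_{2g-3}$ along $\cX$. The monomial $\prod a_m^{\nu_m}$ occurs in the expansion of $s_{g-1}$ at a general point of $\cX$. Therefore
\begin{equation}\label{lex}
\mult_X(s)\ \leq\ \nu=\sum_{m=g-1}^{2g-3}\nu_m\,.
\end{equation}

Now $s_{2g-3}$ is a section of $\lambda^k\otimes\psi^{-l}$, where $l=\sum_{m\leq2g-4}(m+1)\nu_m$. We set
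$$S=s_{2g-3}^{\,2g-2}\cdot a_{2g-3}^{\,l}\ \in\ H^0\big(\cE_{2g-3},\lambda^{(2g-2)k}\big)\,.$$
The section $S$ vanishes along $\cX$ to order $(2g-2)\nu_{2g-3}+l\geq g\nu$.

\begin{lemma}\label{cauchy}
Suppose $\xi=d(z^{2g-2})$ on an embedded disk $|z|^{2g-2}<\varrho\leq1$ centered at $p$. Then the Hodge norm of $S$ at $(C,p,\xi)$ is $O(\varrho^{-g\nu})$, with a constant depending only on $g$ and $s$.
\end{lemma}

\begin{proof}
Let $R^{2g-2}=\varrho$. Break up the zero using the parameters $a_{g-1},\ldots,a_{2g-4}$ only. We obtain a map to $\cE_{g-1}$ from the polydisk $|a_m|<\epsilon R^{2g-3-m}$. The period map decreases the Kobayashi distance, so the polydisk of half the size maps into a ball of fixed radius in Siegel space. There, $\lambda$ has a holomorphic frame whose Hodge norm is bounded above and below in terms of $g$ alone.

In this frame, $s$ is a bounded function, and the value of $s_{2g-3}$ at the center is its Taylor coefficient of $\prod_{m\leq2g-4}a_m^{\nu_m}$. Since $2g-3-m\leq g$, Cauchy's estimate bounds the coefficient by $O(R^{-g\nu})$. In the coordinate $z$, the factor $a_{2g-3}$ is constant.
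\end{proof}

\subsection{Covers of an elliptic curve}
Let $E=\CC/\mathbb Z[i]$. Consider connected covers $C\to E$ of degree $d$ with exactly two ramification points: a point $p$ of index $2g-2$ over $0$, and a point $q$ of index $2$ over some $u\neq0$. Their moduli space is finite and \'etale over $E\setminus0$. It maps to $\cE_{2g-3}$ by pulling back the standard differential of $E$. Let $B$ be the completion of a component.

Covers will always be weighted by the inverse of the order of their automorphism group. Over $u=0$, we measure orders of vanishing in $u$ and sum over the sheets of $B\to E$. On a sheet, the monodromies at $0$ and $u$ are a cycle of length $2g-2$ and a transposition. There are three possibilities as $u\to0$.

\vspace{5pt}
\noindent{\bf Type 1}: {\em The supports are disjoint.} The limit lies in $\cE_{2g-3}\setminus\cE_{2g-2}$.

\vspace{5pt}
\noindent{\bf Type 2}: {\em The supports meet in one element.} The local model is
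$$\xi=y^{2g-3}(y-q)\,dy\,,$$
with $u$ proportional to $q^{2g-1}$. The limit is a cover in $\cE_{2g-2}$ branched only over $0$. Each such cover accounts for $2g-1$ sheets and for one simple zero of $a_{2g-3}$.

\vspace{5pt}
\noindent{\bf Type 3}: {\em The supports meet in two elements.} The cycle splits into cycles of lengths $a+b=2g-2$. Over a fixed small disk around $0$, the component of the cover containing $p$ is an annulus, on which the map is a constant multiple of
$$x\ \mapsto\ u\,(x-1)^{a+b}/x^b\,.$$
The annulus degenerates to a node, and $dx/x$ generates $\psi$ at $p=\{x=1\}$. So $a_{2g-3}$ has order $1$ in $u$. By Lemma \ref{cauchy} with $\varrho=|u|$, the pole of $S$ has order at most $g\nu$ in $u$.

\vspace{5pt}
Let $n_2(B)$ be the number of limits of Type 2, and $n_X(B)$ the number of those which lie in $\cX$. Let $n_3(B)$ be the number of sheets of Type 3. Counting the zeros of $a_{2g-3}$ gives
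$$(2g-2)\deg_B\psi=n_2(B)+n_3(B)\,.$$
The Hodge index theorem, applied to $(2g-2)p-\omega$ on the total space of the family, gives $\deg_B\kappa\leq4g(g-1)\deg_B\psi$. Since $\kappa-\lambda$ is nef,
$$\deg_B\lambda\ \leq\ 2g\,\big(n_2(B)+n_3(B)\big)\,.$$
If $S$ does not vanish identically on $B$, counting its zeros and poles yields
\begin{equation}\label{test}
g\nu\,\big(n_X(B)-n_3(B)\big)\ \leq\ 4g^2k\,\big(n_2(B)+n_3(B)\big)\,.
\end{equation}

\subsection{Proof of Proposition \ref{mult}}
Covers of $E$ with all zeros and marked points over $0$ are the integer points of a stratum in period coordinates. In a stratum of dimension $m$, the number of those of degree at most $D$ is asymptotic to $D^m$ times the Masur--Veech volume divided by $2m$, see \cite{EO}. For type $(2h-2)$, write this as $c_hD^{2h}$.

The volume for type $(2h-2)$ is asymptotic to $4/(2h-1)$ by \cite{Ag,Sa}. Hence $h^2c_h$ is bounded above and below for $h\geq1$. The ratio of the even and odd volumes tends to $1$ by \cite{CMSZ}, and the hyperelliptic volume is negligible \cite{AEZ}. So the proportion $\phi_g$ of the volume carried by $\cX$ tends to $1/2$.

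We sum \eqref{test} over all components $B$ of degree $d\leq D$ on which $S$ is not identically zero. Let $D\to\infty$ with $g$ fixed.

\begin{enumerate}
\item[$\bullet$] The sum of the $n_2(B)$ is at most $(c_g+o(1))D^{2g}$.

\item[$\bullet$] Away from a closed cone of measure zero in $\cX$, the zero locus of $S$ coincides locally with $\cX$. Every integer point of $\cX$ off this cone is a limit of Type 2 on a component included in the sum. So the sum of the $n_X(B)$ is at least $(\phi_gc_g-o(1))D^{2g}$.

\item[$\bullet$] The normalization of a limit of Type 3 is a cover with two marked points over $0$, of indices $a$ and $b$. It arises from at most $ab$ sheets. If it is connected, it lies in a stratum of dimension $2g-1$, and there are only $O(D^{2g-1})$ such covers. Otherwise, it has two components of types $(2h-2)$ and $(2h'-2)$, where $h+h'=g$, $a=2h-1$, and $b=2h'-1$. So the sum of the $n_3(B)$ is at most $(\epsilon_gc_g+o(1))D^{2g}$, where
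$$\epsilon_g=\sum_{h+h'=g}\frac{4hh'\,c_hc_{h'}}{c_g}\binom{2g}{2h}^{-1}=O(1/g)\,.$$
\end{enumerate}
We obtain
$$\nu\,(\phi_g-\epsilon_g)\ \leq\ 4gk\,(1+\epsilon_g)\,.$$
The numbers $\phi_g$ and $\epsilon_g$ do not depend on $s$. Hence $\nu\leq9gk$ for large $g$, and \eqref{lex} completes the proof. \qed

\section{Differentiation}\label{restr}

Bakker and Grushevsky \cite{BG} prove that the slope of the effective cone of $\mm_g$ has order $(\log g)^{-2}$. We need only the following consequence: for every $A$, the class $\lambda-A\delta$ is $\mathbb Q$-effective for all sufficiently large $g$.

\begin{proposition}\label{form}
Let $g$ be sufficiently large, and let $Y\subset\MM_g$ be an irreducible subvariety which contains $X^+$ or $X^-$. There are $k>0$ and a nonzero section $s$ of $\lambda^k$ on the reduced substack over $Y$, of bounded Hodge norm, such that
$$\ord_f(s)\ \geq\ 12k\,\big(w(f)+\delta(f)\big)$$
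for every arc $f$ in $Y$.
\end{proposition}

\begin{proof}
The general curve of $X^\pm$ is not hyperelliptic, and $\dim X^\pm=2g-1$. Nonhyperelliptic curves with automorphisms depend on at most $2g-2$ moduli. Hence $X^\pm$ and $Y$ meet $M_g^\circ$.

Let $A=3000$. Apply \cite{BG} and Proposition \ref{vanish} with the constant $13A$, and multiply suitable powers of the two sections. Since $\kappa\cong\lambda^{12}(-\delta)$, we obtain a nonzero section $s_0$ of
$$L=\lambda^{k_0}(-Ak_0\delta)$$
with $v_\gamma(s_0)\geq Ak_0w(\gamma)$ for all $\gamma$. By Proposition \ref{mult} and semicontinuity,
$$M=\mult_Y(s_0)\ \leq\ 9gk_0\,.$$
Fix a point $y\in Y\cap M_g^\circ$ at which the multiplicity is exactly $M$. Replacing $s_0$ by a power preserves all these properties, so $k_0$ may be taken as large as we wish.

The derivatives of $s_0$ of order less than $M$ vanish on $Y$. Those of order $M$ therefore define a section of $\Sym^M\Omega_{\mm_g}\otimes L$ over $Y$ which is nonzero at $y$. By Lemma \ref{span}, it pairs nontrivially at $y$ with a product
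$$Q=R_{\sigma_1}\cdots R_{\sigma_l}\cdot P\,,\qquad\deg P\leq d_0\,,\qquad lr(2g-2)\leq M\,.$$
Since $\kappa$ is ample and $y\in M_g^\circ$, the factor $P$ extends to a global symmetric tensor with values in $\kappa^{b_0}$. The integers $d_0$ and $b_0$ depend only on $g$ and $y$. The pairing is a nonzero section $s$ of $L\otimes\kappa^{4rl+b_0}$ over $Y$. For $g$ and $k_0$ large,
$$rl+d_0\leq5k_0\,,\qquad4rl+b_0\leq20k_0\,.$$

Let $f$ be an arc in $Y$ with automorphism $\gamma$. In the coordinates $x_j$, we have $s=\sum_{|I|=M}Q_I\,\partial^Is_0$. By \eqref{ordv} and Lemma \ref{ordres},
$$\ord_f(\partial^Is_0)\geq v_\gamma(s_0)-\alpha\cdot I\,,\qquad
\ord_f(Q_I)\geq\alpha\cdot I-(rl+d_0)\,w(f)\,.$$
For the factor $P$, we have used that $\alpha_j\leq w(f)$ for all $j$. Hence $s$ has order at least $(A-5)k_0w(f)$ as a section of $L\otimes\kappa^{4rl+b_0}$.

Finally, view $s$ as a section of $\lambda^k$, where
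$$k=k_0+12(4rl+b_0)\leq241k_0\,.$$
The order increases by at least $Ak_0\delta(f)$, and the Hodge norm is bounded. Since $A-5\geq12\cdot241$, the proof is complete.
\end{proof}

\section{Curvature}\label{curv}

\subsection{The Higgs field}
Let $Y$, $k$, and $s$ be as in Proposition \ref{form}. We define
$$Z=\{s=0\}\cup(Y\setminus M_g^\circ)\,.$$
Let $V$ be either $\CC$ or a nonsingular projective variety. Let $\varphi:V\to Y$ be a nonconstant holomorphic map with image not contained in $Z$. Over $\varphi^{-1}(M_g^\circ)$, there is a family of curves, with Higgs field
$$\theta:\EE\to\EE^\vee\otimes\Omega_V\,.$$
By the Torelli theorem, the generic rank $r$ of $\theta$ satisfies $1\leq r\leq g$. We measure $\theta$ and $s$ with the Hodge metric and a smooth metric on $V$, which is Euclidean if $V=\CC$.

\begin{lemma}\label{bounded}
The function $\|\Lambda^r\theta\|\cdot\|s\|^{1/2k}$ is bounded near every point of $V$ outside an analytic subset of codimension at least $2$.
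\end{lemma}

\begin{proof}
We must consider a general point of a divisor $\{t=0\}$ which maps to the complement of $M_g^\circ$. Let $(t,y)$ be local coordinates, and let $f$ be the arc $\{y=0\}$, with central curve $C$ and automorphism $\gamma$. After the base change $t=\tau^e$, the map $\varphi$ lifts equivariantly to $\Def(C)$. If $w(f)=\delta(f)=0$, then $\theta$ is holomorphic. We assume $w(f)+\delta(f)>0$.

Choose a frame of $\EE$ consisting of eigenvectors of $\gamma$. A noninvariant eigenvector in $H^0(C,\omega_C)$ vanishes outside $W$, and $h^0(W,\omega_W)\leq w(f)$. So at most $w(f)$ vectors of the frame are not invariant. By stability, at most $3w(f)$ nodes lie on $W$. The smoothing parameter of any other node has exponent $0$ and contributes at least $1$ to $\delta(f)$. Thus $C$ has at most $3w(f)+\delta(f)$ nodes.

The Higgs field has logarithmic poles:
$$\theta=\theta_0(\tau,y)\,\frac{dt}t+\sum_j\theta_j(\tau,y)\,dy_j\,,$$
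with holomorphic matrices $\theta_0$ and $\theta_j$. The rank of $\theta_0(0,y)$ is at most the number of nodes. The block of $\theta_0$ indexed by the invariant vectors is a holomorphic function of $(t,y)$. Hence $\theta$ is the sum of a bounded map and a map of size $O(1/|t|)$ and rank at most $5w(f)+\delta(f)$.

Up to powers of $\log|t|$, we conclude
$$\|\Lambda^r\theta\|=O\big(|t|^{-5w(f)-\delta(f)}\big)\,,\qquad
\|s\|^{1/2k}=O\big(|t|^{6w(f)+6\delta(f)}\big)\,.$$
The second estimate is Proposition \ref{form}, as the point was chosen general on the divisor.
\end{proof}

\subsection{A positive line bundle}
Let $\eta$ be the curvature form of the Hodge metric on $\lambda$. By Griffiths' formula, the curvature of $\EE$ is semipositive and is given by $\theta^*\theta$. So $\eta(v,\bar v)$ is a constant multiple of $\|\theta(v)\|^2$. Curvature increases in quotients, and $\theta^*\theta$ vanishes on $\ker\theta$. Hence $\det(\EE/\ker\theta)$ has curvature at least $\eta$.

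On a dense open set of $V$ with analytic complement, $\Lambda^r\theta$ defines a nonzero map
$$\Phi:\ \EE^{\otimes r}\otimes\det(\EE/\ker\theta)\ \longrightarrow\ \Omega_V^{\otimes r}\,,\qquad\|\Phi\|=O(\|\Lambda^r\theta\|)\,.$$
Let $\cG\subset\Omega_V^{\otimes r}$ be the saturated subsheaf on $V$ which agrees generically with the image, and let $\rho$ be its rank. On the open set where $\cG$ is a quotient bundle of the source, it inherits a metric $|\cdot|_h$. The curvature of $\det\cG$ is at least $\rho\eta$. Therefore the metric
$$|\cdot|_h\ \|s\|^{-\rho/2k}$$
on $\det\cG$ has curvature at least $\rho\eta/2$.

For $x\in\cG$, we have $|x|\leq\|\Phi\|\,|x|_h$, where $|x|$ is the smooth norm. By Lemma \ref{bounded}, the local plurisubharmonic weights of the new metric are locally bounded above outside codimension $2$. So they extend to $V$. We have obtained a singular metric on the line bundle $\det\cG$ with curvature current
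\begin{equation}\label{current}
T\ \geq\ \frac\rho2\,\eta\,.
\end{equation}

\subsection{Proof of Theorem \ref{main3}}
Let $V$ be a resolution of a positive dimensional subvariety of $Y$ not contained in $Z$. The form $\eta$ is strictly positive on an open set. By \eqref{current} and \cite{Bou}, the line bundle $\det\cG\subset\Omega_V^{\otimes r\rho}$ is big. By Campana and P\u aun \cite[Theorem 7.11]{CP}, a nonsingular projective variety is of general type if a tensor power of its cotangent bundle contains a big line bundle. Property (i) of Definition \ref{def} follows.

If $V=B$ is a projective curve, then $\cG=\Omega_B^{\otimes r}$. Integration of \eqref{current} gives
$$\deg_B\lambda\ \leq\ 2r\,\big(2g(B)-2\big)\,.$$
The left side is positive and $r\leq g$, so the stated inequality holds.

Finally, suppose $V=\CC$. The weight of the metric in the frame $dz^{\otimes r}$ is $\log u$, where $u=\|\Phi\|^2\|s\|^{1/k}$ is not identically zero. Since $\|s\|$ is bounded, $u^{1/r}=O(\|\theta\|^2)$. By \eqref{current},
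$$i\partial\bar\partial\log u^{1/r}\ \geq\ c\,u^{1/r}\,i\,dz\wedge d\bar z$$
as currents on $\CC$, for a constant $c>0$. The Ahlfors--Schwarz lemma \cite[Section 3]{De} forces $u=0$, a contradiction. Property (ii) follows. \qed

\section{Theorems \ref{main1} and \ref{main2}}

\subsection{Markings}

\begin{lemma}\label{lift}
Let $g\geq g_0$, and let $H\subset\MM_{g,n}$ be an irreducible subvariety which meets $M_{g,n}$. If the image $Y\subset\MM_g$ of $H$ contains $X^+$ or $X^-$, then $H$ is pseudo-hyperbolic.
\end{lemma}

\begin{proof}
Let $Z\subset Y$ be as in Section \ref{curv}. Let $Z'\subsetneq H$ be the union of the preimage of $Z$ and the boundary.

A subvariety of $H$ not contained in $Z'$ maps onto a variety of general type, or a point, in $Y$. The components of a general fiber are birational to subvarieties of $C^n$ for a curve $C$ of genus $g$, so they are of general type. The Kodaira dimension is additive over a base of general type \cite{Vi}, which proves (i).

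An entire curve in $H$ not contained in $Z'$ has constant image $[C]\in M_g^\circ$. Its projections to $C$ are also constant. As it meets $M_{g,n}$, it is constant.
\end{proof}

\subsection{Proof of Theorem \ref{main1}}
Neither the labelling nor the parts equal to $0$ affect the image of a component in $\MM_g$. Start with a general point of the even or odd component of $\cH_g(2g-2)$, and break up the zero into zeros of type $\mu$ as in Section \ref{flag}. The nearby curves are not hyperelliptic. If all parts of $\mu$ are even, the parity is preserved.

By \cite{KZ}, every nonhyperelliptic component is reached in this way. Its image therefore contains $X^+$ or $X^-$ in its closure, and Lemma \ref{lift} applies. \qed

\subsection{Proof of Theorem \ref{main2}}
We may assume that $\mu$ has no parts equal to $0$. We may also assume that its polar part is not a single simple pole, since $\cH_g(\mu)$ is then empty.

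We first need a differential $\zeta$ on $\mathbb P^1$ of type $(\mu,-2g)$ with residue $0$ at the last pole. Consider a stratum in genus $0$ with $p\geq1$ multiple poles, of orders $b_1,\ldots,b_p$. Gendron and Tahar \cite{GT} show that every vector of residues with sum $0$ which is nonzero at the simple poles is realized, with one exception: the zero vector is not realized if some zero has order greater than $\sum b_j-p-1$.

If $\mu$ has at least two poles, we prescribe nonzero residues at them. If $\mu$ has a single pole, of order $b$, then it has at least two zeros. Each has order at most $b+2g-3$, so the zero vector is realized. In both cases, $\zeta$ exists.

Attach $(\mathbb P^1,\zeta)$ at its last pole to the zero of a differential of type $(2g-2)$ on a general curve $C$ of $X^+$ or $X^-$. The result is a twisted canonical divisor \cite{FP}, with $C$ on the upper level. The global residue condition holds, so by \cite{BCGGM} it lies in the closure of $\cH_g(\mu)$. The nearby curves are not hyperelliptic.

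By \cite{Boi}, there are at most two nonhyperelliptic components, up to relabelling. If there are two, they are distinguished by an Arf invariant, which is additive across the separating node. Changing the parity on $C$ then changes the component. Hence every nonhyperelliptic component is reached, and Lemma \ref{lift} applies. \qed

\end{document}
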